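# On the Complete Integrability of Quantum Groups and Dual Poisson Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Commutative subalgebras of $U_q(\mathfrak g)$ are studied by means of transfer matrices attached to a reduced word in the affine Weyl group. For every simple Lie algebra $\mathfrak g$ and every $q$ which is not a root of unity, $U_q(\mathfrak g)$ is shown to contain $\frac12(\dim\mathfrak g+\operatorname{rank}\mathfrak g)$ commuting, algebraically independent elements, and no more. At $q=1$ one obtains a complete family of regular functions on the dual Poisson group. These are multiplicative analogues of the Mishchenko–Fomenko theorem and of its quantization. The proof introduces auxiliary Darboux variables, one letter of the word at a time, and then eliminates them.

## 1. Introduction

A Poisson variety of dimension $n$ whose generic symplectic leaves have dimension $2N$ carries at most $n-N$ independent functions in involution. A family of this size is called complete. For the dual of a simple Lie algebra $\mathfrak g$ of rank $r$ with $N$ positive roots, the size is $N+r$. Mishchenko and Fomenko [MF] found complete families of polynomials by shifting the argument; see [VY] for other Lie algebras. Vinberg [Vi] asked for commuting lifts to $U(\mathfrak g)$, and these were constructed in [Ry], [FFT].

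The same two questions arise for the dual Poisson group $G^*$ and for the quantum group $U_q(\mathfrak g)$. In type A they are answered by Gelfand–Tsetlin systems and by the evaluation homomorphism from the quantum loop algebra [Ji], [AM]. Neither construction carries over to general $\mathfrak g$.

The methods that apply to all types give less. The Ginzburg–Weinstein map [GW] is transcendental. Cluster coordinates [GS] require a finite extension of the center. Li, Li and Lu [LLL] obtain polynomial integrable systems from lowest order terms of log-canonical coordinates, but on linearizations of Poisson groups. We know of no earlier answer to either question for general $\mathfrak g$.

In this paper both questions are answered affirmatively in all types. The algebra $U_q(\mathfrak g)$ contains $N+r$ commuting, algebraically independent elements, this number is optimal, and $G^*$ carries a complete family of regular functions.

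The starting point is an idea of Beals and Sattinger [BS]. They cut a 2-form on $GL(n)$ into rank one pieces along a reduced word for the longest permutation. They then used half of the resulting logarithmic Darboux coordinates to complete a family of commuting flows which was too small. We use a reduced word in the affine Weyl group. Its rank one pieces supply the spectral parameter that $U_q(\mathfrak g)$ lacks, at the cost of auxiliary $q$-commuting variables. The exponents which matter lie in a symplectic space, and restriction to half of a Darboux basis leaves commuting elements of $U_q(\mathfrak g)$ itself.

Several other ingredients are borrowed. The product of rank one factors is Feigin's construction [Be]. The transfer matrix is a degenerate form of Sklyanin's double-row matrix [Sk], and its multiplicativity is proved as for Drinfeld's central elements [Dr]. The count of spectral invariants uses the cohomological method familiar from Hitchin systems; compare [HM], and [Wi] for affine Coxeter words. Leading exponents are used as in [KK].

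Section 2 reviews what is needed about $U_q(\mathfrak g)$. In section 3 we construct the transfer matrices and state the main theorems. Section 4 analyzes the 2-form attached to a word, and section 5 counts the spectral invariants at $q=1$. The theorem for generic $q$ is proved in section 6, and special values of $q$ are treated in section 7.

## 2. Quantum groups and leading exponents

Let $G$ be the simply connected group of $\mathfrak g$, with weight lattice $P$, fundamental weights $\omega_i$, highest root $\theta$ and Weyl group $W$. Short roots have $(\alpha,\alpha)=2$. Choose $d$ with $d(P,P)\subset\mathbb Z$, and put $\mathbb K=\mathbb C(v)$, $q=v^d$.

The $\mathbb K$-algebra $U=U_q(\mathfrak g)$ has generators $E_i,F_i$ $(1\le i\le r)$ and $K_\lambda$ $(\lambda\in P)$, with the conventions of [Ja]:
$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad K_i=K_{\alpha_i}.$$
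The quantum loop algebra $\hat U\supset U$ has further generators $E_0,F_0$, with $\alpha_0=-\theta$. All modules are finite-dimensional and of type 1. For a root $\beta$ put
$$q_\beta=q^{(\beta,\beta)/2},\qquad \exp_\beta(y)=\sum_{n\ge0}q_\beta^{n(n-1)/2}\,y^n/[n]_{q_\beta}!\,.$$
If $yy'=q_\beta^2\,y'y$, then $\exp_\beta(y+y')=\exp_\beta(y)\exp_\beta(y')$.

**(2.1) Definition.** A *monomial basis* of an algebra is a basis $(m_\gamma)$, indexed by a submonoid of a totally ordered lattice, with two properties.

1. $m_\gamma m_{\gamma'}=q^{\phi(\gamma,\gamma')}m_{\gamma+\gamma'}+$ lower terms, where $\phi$ is bilinear.
2. Products of $n$ elements of a fixed finite set involve only indices of norm $O(n)$.

The largest index occurring in $y\ne0$ is its *leading exponent* $\nu(y)$. The *skew form* of the basis is $\phi(\gamma,\gamma')-\phi(\gamma',\gamma)$.

Clearly $\nu(yy')=\nu(y)+\nu(y')$. Commuting elements with linearly independent leading exponents are algebraically independent. If $q$ is not a root of unity, commuting elements have orthogonal leading exponents.

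**Lemma 2.1.** *Suppose a subalgebra $C$ contains, for each $n$, a subspace of dimension at least $cn^s$ $(c>0)$ involving only indices of norm $O(n)$. Then $\nu(C)$ spans a space of dimension at least $s$. This applies if $C$ contains $s$ elements whose ordered monomials are linearly independent.*

*Proof.* A subspace of dimension $k$ has $k$ distinct leading exponents. A lattice of rank less than $s$ has $O(n^{s-1})$ points of norm $O(n)$. ∎

Choose root vectors along a reduced word for $w_0$, and put $\bar E_\beta=(q_\beta-q_\beta^{-1})E_\beta$ and $\bar F_\beta=(q_\beta-q_\beta^{-1})F_\beta$. By [DK, §1.7] the PBW monomials $\bar F^bK_\lambda\bar E^a$ form a monomial basis of $U$. Here their filtration is refined by any total order on $P$. Modulo lower terms the $E$'s commute with the $F$'s, and for $\alpha$ preceding $\beta$
$$E_\alpha E_\beta\equiv q^{\pm(\alpha,\beta)}E_\beta E_\alpha,\qquad F_\alpha F_\beta\equiv q^{\pm(\alpha,\beta)}F_\beta F_\alpha,\tag{2.2}$$
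with signs independent of the roots. We write $\omega_U$ for the skew form.

By [DP, §12] the $\mathbb C[v^{\pm1}]$-span of these monomials is a subalgebra. Its reduction at $v=1$ is $\mathbb C[G^*]$, with the Poisson bracket induced by $[\,,]/(v-1)$. We call this reduction the *limit*. Elements with algebraically independent limits have linearly independent ordered monomials, because a relation could be rescaled to have a nonzero limit.

The $R$-matrix of $U$ is $R=\varkappa\bar R$. Here $\varkappa$ acts by $q^{(\lambda,\mu)}$ on vectors of weight $(\lambda,\mu)$, and $\bar R$ is an ordered product of the factors $\exp_\beta(F_\beta\otimes\bar E_\beta)$; see [Ja], [CP]. It satisfies
$$R\Delta=\Delta^{op}R,\qquad(\Delta\otimes1)R=R_{13}R_{23},\qquad(1\otimes\Delta)R=R_{13}R_{12}.$$
For a module $V$ define matrices with entries in $U$ by
$$L_V^-=(\pi_V\otimes1)R,\qquad L_V^+=(\pi_V\otimes1)R_{21}^{-1},\qquad x_V=(L_V^-)^{-1}L_V^+.$$
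The entries of the $x_V$ span a subalgebra $\mathcal O\subset U$, the reflection equation algebra [Ma]. By the product formula, the limits of $L^\pm$ are the two triangular components of a point of $G^*$. The limit of $x$ is therefore a dominant map $G^*\to G$. It is a Poisson map for the Semenov-Tian-Shansky bracket on $G$ [Se].

We need three facts about loop algebras.

- **(2.3)** For $1\le i\le r$ there is a $\hat U$-module $V_i$ whose weights are $\le\omega_i$, with $\omega_i$ of multiplicity one. It has a global basis, and hence a limit at $v=1$ [Ka, §5].
- **(2.4)** The Grothendieck ring of $\hat U$-modules is commutative [FR].
- **(2.5)** The simple finite-dimensional modules of $\mathfrak g[z,z^{-1}]$ are tensor products of evaluation modules [Ra].

## 3. Transfer matrices; the main results

For one choice of sign in $\mu=\pm2\rho^\vee$, the translation $t_\mu$ is the longest element of the coset $t_\mu W$ in the affine Weyl group. It then has a reduced word $\mathbf{ab}$, where $\mathbf b$ is a reduced word for $w_0$. The word $\mathbf{abab}$ is reduced and represents $u=t_{2\mu}$. We work with
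$$\mathbf{aba}=(i_1,\dots,i_m).$$
Let $J$ be the set of positions of the middle block $\mathbf b$. Put $\beta_k=\alpha_{i_k}$ and $d_i=\langle\omega_i,4\rho^\vee\rangle$. Taking linear parts and lengths, we find
$$s_{\beta_1}\cdots s_{\beta_m}=\prod_{k\in J}s_{\beta_k}=w_0,\qquad m+N=\ell(u)=2\sum_id_i.\tag{3.1}$$

Let $\mathbb T_k$ be generated by $Y_k$ and a copy $\{H_{k,\lambda}\}$ of the group $P$, with
$$H_{k,\lambda}Y_k=q^{(\lambda,\beta_k)}Y_kH_{k,\lambda}.$$
Put $\mathbb T=\mathbb T_1\otimes\dots\otimes\mathbb T_m$. For a $\hat U$-module $V$, let $h_k$ be the diagonal matrix which equals $H_{k,\lambda}$ on the weight space $\lambda$. The rank one factors are
$$L_k=h_k\exp_{\beta_k}(F_{i_k}\otimes Y_k),\qquad L_k^0=\begin{cases}L_k,&i_k\ne0,\\ h_k,&i_k=0.\end{cases}$$
Define
$$A_V=L^+L_1\cdots L_m,\qquad B_V=L^-L_1^0\cdots L_m^0,\qquad\tau_V=\operatorname{tr}_V\bigl(K_{2\rho}B_V^{-1}A_V\bigr)\in U\otimes\mathbb T.$$
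On $V\otimes V'$, an unprimed matrix acts in the first factor and a primed matrix in the second.

**Lemma 3.1.** *We have $A_{V\otimes V'}=AA'$ and $B_{V\otimes V'}=BB'$. Moreover*
$$RBB'=B'BR,\qquad RBA'=A'BR.\tag{3.2}$$

*Proof.* Entries of different factors commute, so it suffices to treat one factor at a time. For $L^\pm$ the assertions are the coproduct formulas for $R$ and the Yang–Baxter equation.

For the $k$-th factor write $i=i_k$ and drop the index $k$. Since $h^{-1}Yh=K_i^{-1}Y$,
$$LL'=hh'\exp_\beta(F_iK_i'^{-1}Y)\exp_\beta(F_i'Y)=hh'\exp_\beta(\Delta(F_i)Y).$$
This proves multiplicativity. Together with $R\Delta=\Delta^{op}R$, it gives (3.2), except for the second identity when $i=0$.

In that case we must show
$$Rhh'\exp_\beta(F_0'Y)=hh'\exp_\beta(K_0^{-1}F_0'Y)R.$$
Now $R$ commutes with $hh'$. Also $\bar R$ commutes with $F_0'$, because $[E_j,F_0]=0$ for $j\neq0$. Finally $\varkappa F_0'=K_0^{-1}F_0'\varkappa$. ∎

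**Proposition 3.2.** *The elements $\tau_V$ commute with one another and with the entries of every $B_{V'}$.*

*Proof.* Put $M'=B'^{-1}A'$. Then (3.2) gives
$$M'B=B\,RM'R^{-1}.\tag{3.3}$$
Write $R=\sum a\otimes b$. Since $R^{-1}=(1\otimes S^{-1})R$,
$$RM'R^{-1}=\sum a\otimes b_{(2)}M'S^{-1}(b_{(1)}).$$
As $S^{-1}(b)K_{2\rho}=K_{2\rho}S(b)$, the partial trace of $K_{2\rho}'RM'R^{-1}$ over $V'$ is $\tau_{V'}$ times the identity. Hence (3.3) yields $\tau_{V'}B=B\tau_{V'}$.

Using this with the two modules interchanged, we get
$$\tau_{V\otimes V'}=\operatorname{tr}_{V'}\bigl(K_{2\rho}'B'^{-1}\tau_VA'\bigr)=\tau_V\tau_{V'}.$$
Also $\tau$ is additive on exact sequences. Commutativity now follows from (2.4). ∎

Twisting $V$ by $F_0\mapsto zF_0$, $E_0\mapsto z^{-1}E_0$ gives a polynomial $\tau_V(z)$. Let $\mathcal M$ be the commutative algebra generated by the coefficients of the $\tau_{V_i}(z)$.

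To locate $\mathcal M$, move the diagonal factors to either side. With $h=h_1\cdots h_m$ we have $L_1\cdots L_m=\tilde nh=hn$, where
$$\tilde n=\prod_k\exp_{\beta_k}(F_{i_k}K_{i_k}\otimes X_k),\qquad n=\prod_k\exp_{\beta_k}(F_{i_k}\otimes Z_k),$$
$$X_k=H_{1,-\beta_k}\cdots H_{k,-\beta_k}Y_k,\qquad Z_k=Y_kH_{k+1,\beta_k}\cdots H_{m,\beta_k}.$$
Let $\tilde n^0,n^0$ be the same products with the factors $i_k=0$ omitted. Then
$$\tau_V=\operatorname{tr}\bigl(K_{2\rho}h^{-1}(\tilde n^0)^{-1}x_V\,\tilde n\,h\bigr).\tag{3.4}$$
Conjugation by an entry of $h$ multiplies each monomial $X^a$ by a power of $q$. Hence $\mathcal M\subset\mathcal O\otimes\mathbb K[X]$, where $\mathbb K[X]$ is the algebra generated by the $X_k$.

Our main results are obtained by eliminating these variables.

**Theorem 3.3.** *The subalgebra $\mathcal O\subset U$ contains $N+r$ commuting, algebraically independent elements. No commutative subalgebra of $U$ has larger transcendence degree.*

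**Theorem 3.4.** (a) *If $q\in\mathbb C^*$ is not a root of unity, the maximal transcendence degree of a commutative subalgebra of the complex algebra $U_q(\mathfrak g)$ is $N+r$.*

(b) *There are $N+r$ algebraically independent regular functions on $G$ which are in involution for the Semenov-Tian-Shansky bracket. Their pullbacks form a complete family on $G^*$.*

Theorem 3.3 is proved in section 6, and Theorem 3.4 in section 7.

## 4. The 2-form of a word

Let $\beta_1,\dots,\beta_m$ be any sequence of roots, and let $e_k$ be the standard basis of $\mathbb Q^m$. For $a,b\in\mathbb Q^m$ put $\beta a=\sum a_k\beta_k$ and
$$\omega(a,b)=\sum_{j<k}(a_jb_k-a_kb_j)(\beta_j,\beta_k),$$
$$\langle a,b\rangle=\omega(a,b)+(\beta a,\beta b)=\sum_ka_kb_k(\beta_k,\beta_k)+2\sum_{j<k}a_jb_k(\beta_j,\beta_k).$$
The second form is triangular, hence nondegenerate. For the word of section 3, the definitions of $X_k$ and $Z_k$ give
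$$X^aX^b=q^{\omega(a,b)}X^bX^a,\qquad Z^bX^a=q^{\langle b,a\rangle}X^aZ^b.\tag{4.1}$$

**Lemma 4.1.** *Let $S=\{k_1<\dots<k_l\}$ and $\gamma\in P\otimes\mathbb Q$. Suppose $c\in\mathbb Q^S$ satisfies $\langle c,e_k\rangle=(\gamma,\beta_k)$ for all $k\in S$. Then*
$$\gamma-2\beta c=s_{\beta_{k_l}}\cdots s_{\beta_{k_1}}\gamma,$$
*and $c=0$ if $\gamma=0$.*

*Proof.* Put $\gamma_k=\gamma-2\sum_{j\le k}c_j\beta_j$. For $k\in S$ the hypothesis reads $c_k(\beta_k,\beta_k)=(\gamma_{k-1},\beta_k)$, so $\gamma_k=s_{\beta_k}\gamma_{k-1}$. Both assertions follow by induction on $k$. ∎

**Proposition 4.2.** *For the word of section 3, the space*
$$\Sigma=\{a\in\mathbb Q^m:\ \langle e_k,a\rangle=0\text{ for all }k\in J\}$$
*has dimension $m-N$, and $\omega$ is nondegenerate on it.*

*Proof.* The dimension is clear. Suppose $a\in\Sigma$ and $\omega(a,\Sigma)=0$. Then $\omega(a,\cdot)=\langle p,\cdot\rangle$ for some $p\in\mathbb Q^J$. With $\gamma=\beta a$ this says
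$$\langle a-p,e_k\rangle=(\gamma,\beta_k)\quad\text{for all }k.$$
For $k\in J$ we have $\langle a,e_k\rangle=2(\gamma,\beta_k)-\langle e_k,a\rangle=2(\gamma,\beta_k)$. Therefore
$$\langle p,e_k\rangle=(\gamma,\beta_k)\quad\text{for }k\in J.$$
Apply Lemma 4.1 to the whole word and to the subword $J$. By (3.1),
$$\gamma-2\beta(a-p)=w_0\gamma,\qquad\gamma-2\beta p=w_0\gamma.$$
Adding gives $w_0\gamma=0$. Thus $\gamma=0$, and the lemma gives $a-p=p=0$. ∎

**Proposition 4.3.** *A subspace which is isotropic for $\omega_U$ has dimension at most $N+r$.*

*Proof.* Take for $\beta_1,\dots,\beta_N$ the positive roots in their order. By (2.2), a vector $(a,b,\lambda)$ in the kernel of $\omega_U$ satisfies
$$\beta a=\beta b,\qquad\omega(a,e_k)=\pm(\lambda,\beta_k),\qquad\omega(b,e_k)=\pm(\lambda,\beta_k),$$
with signs independent of $k$. Thus $\langle a,e_k\rangle=(\gamma,\beta_k)$, where $\gamma=\beta a\pm\lambda$. If $\gamma=0$, we obtain in turn $a=0$, $\lambda=0$, $\langle b,\cdot\rangle=0$ and $b=0$.

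So the kernel has dimension at most $r$, in a space of dimension $2N+r$. ∎

## 5. Spectral invariants at $q=1$

Let $f_1,\dots,f_r$ be the negative Chevalley generators of $\mathfrak g$, and let $f_0=ze_\theta$. Put
$$p(z)=\exp(t_1f_{i_1})\cdots\exp(t_mf_{i_m}),\qquad g(z)=p(z)y,\quad y\in G.$$
Let $\chi_1,\dots,\chi_r$ be the fundamental characters of $G$.

**Proposition 5.1.** *As functions of $(t,y)$, the coefficients of the polynomials $\chi_i(g(z))$ include $\frac12(m+N)+r$ algebraically independent ones.*

*Proof.* Let $I\subset G(\mathbb C[[z^{-1}]])$ be the Iwahori subgroup lying over the positive Borel subgroup $B_+$, and let $\mathfrak i$ be its Lie algebra. Restrict $(t,y)$ to
$$\Omega=(\mathbb C^*)^m\times B_+w_0B_+.$$
Since $\mathbf{abab}$ is reduced, $g\in IuI$.

The map $(t,y)\mapsto g$ is injective on $\Omega$. Indeed, $uw_0$ is shortest in its coset modulo $W$, so the class of $g$ in the affine Grassmannian determines $pI$. This determines $t$, by uniqueness of the minimal gallery of a given reduced type. Hence the map is generically an immersion.

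The irregular elements of $G$ have codimension three [St]. So for generic $(t,y)$, the element $g(z)$ is regular at every $z\in\mathbb C$. Fix a point of $\Omega$ where both generic properties hold.

Let $\mathcal E_0\subset\mathcal E$ be the vector bundles on $\mathbb P^1$ which are trivial with fiber $\mathfrak g$ over $\mathbb C$, and whose completed stalks at $\infty$ are $\mathfrak i$ and $\mathfrak i+\operatorname{Ad}_g\mathfrak i$. The bundle $\mathcal E_0$ is a sum of $N+r$ line bundles of degree $0$ and $N$ of degree $-1$. The quotient $\mathcal E/\mathcal E_0$ has length $\ell(u)$. Therefore
$$H^1(\mathcal E_0)=0,\qquad\dim H^0(\mathcal E)=N+r+\ell(u)=\dim\Omega.$$
Each tangent vector $\dot gg^{-1}$ is polynomial in $z$ and tangent to $IuI$, so it is a section of $\mathcal E$. Thus the tangent space of $\Omega$ is identified with $H^0(\mathcal E)$.

Let $\mathcal L_i$ be the sheaf of functions with a pole of order at most $d_i$ at $\infty$. We claim that the differentials $d\chi_i(\xi)=\operatorname{tr}_{V(\omega_i)}(\xi g)$ define a surjection of sheaves
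$$d\chi:\mathcal E\longrightarrow\bigoplus_i\mathcal L_i.$$
Over $\mathbb C$ this is Steinberg's criterion for regularity [St].

At $\infty$, write $g=b_1z^{\sigma}b_2$ with $b_1,b_2\in I$ and $\sigma=\pm4\rho^\vee$. For $\xi=\eta+\operatorname{Ad}_g\eta'$ with $\eta,\eta'\in\mathfrak i$,
$$d\chi_i(\xi)=\operatorname{tr}\bigl(z^\sigma b_2(\eta+\eta')b_1\bigr).$$
The maximum of $\sigma$ on the weights of $V(\omega_i)$ is $d_i$, attained at a single extremal weight $\lambda_i$. So the pole has order at most $d_i$. The coefficient of $z^{d_i}$ is a nonzero constant times $\lambda_i(H)$, where $H$ is the Cartan component of $(\eta+\eta')(\infty)$. The $\lambda_i$ are linearly independent, and the claim follows.

The kernel $\mathcal K$ of $d\chi$ contains $(1-\operatorname{Ad}_g)\mathcal E_0$, and both sheaves have rank $\dim G-r$. The smaller one is a quotient of $\mathcal E_0$, so its $H^1$ vanishes. Its cokernel in $\mathcal K$ is torsion, so $H^1(\mathcal K)=0$ as well.

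Hence $H^0(\mathcal E)$ maps onto $\bigoplus H^0(\mathcal L_i)$. By (3.1) the latter has dimension $\sum(d_i+1)=\frac12(m+N)+r$. ∎

**Corollary 5.2.** *The algebra $\mathcal M$ contains $\frac12(m+N)+r$ elements with algebraically independent limits.*

*Proof.* By (3.4), the limit of $\tau_{V_i}(z)$ is the trace of $g(z)$ in the limit of $V_i$, where $t_k=X_k$ and $y=p(0)^{-1}x$. The map $(X,x)\mapsto(t,y)$ is dominant.

By (2.3) and (2.5), this trace equals $\chi_i(g(c_iz))$ for some $c_i\ne0$, plus a polynomial in functions $\chi_j(g(cz))$ with $\langle\omega_j,\rho^\vee\rangle<\langle\omega_i,\rho^\vee\rangle$. By induction on $\langle\omega_i,\rho^\vee\rangle$, every coefficient of $\chi_i(g(z))$ is the limit of an element of $\mathcal M$. Now apply Proposition 5.1. ∎

## 6. Proof of Theorem 3.3: elimination of the Darboux variables

Grade the domain $U\otimes\mathbb T$ by $\mathbb Z^m$, with $\deg Y_k=e_k$ and the other generators of degree zero. Order $\mathbb Z^m$ first by $\sum_ka_k$, then by $\sum_{k\in J}a_k$, and then lexicographically. Let $\operatorname{in}(y)$ be the component of $y$ of highest degree. If two elements commute, so do their highest components.

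For $0\ne y\in\mathcal M$ we have
$$\operatorname{in}(y)=c(y)\otimes X^{a(y)},\qquad0\neq c(y)\in\mathcal O.$$
The commuting elements we seek will be among the $c(y)$.

**Lemma 6.1.** *For every nonzero $y\in\mathcal M$, the exponent $a(y)$ lies in $\Sigma$.*

*Proof.* Write $L^-=D\bar L$, with $D$ diagonal and $\bar L$ unipotent. Then
$$B=Dh\,(h^{-1}\bar Lh)\,n^0,$$
and $Dh$ is the diagonal part of $B$. By Proposition 3.2, $\mathcal M$ commutes with the entries of $(h^{-1}\bar Lh)n^0$.

Let $n_J$ be the product of the factors of $n$ with $k\in J$. Let $\operatorname{in}'$ denote the highest component for the first two degrees in our order. Consider an entry of $(h^{-1}\bar Lh)n^0$ which lowers weights by $\gamma$. Its terms have total degree at most $\operatorname{ht}\gamma$, with equality only for the terms coming from $n^0$ alone. Among these, the terms of $n_J$ have the largest second degree.

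Thus every nonzero entry of $n_J$ is $\operatorname{in}'$ of an element commuting with $y$. It follows that $\operatorname{in}'(y)$ commutes with the algebra $\mathcal N$ generated by the entries of $n_J$ in the modules $V_i$. Consequently $\operatorname{in}(y)$ commutes with $Z^b$ for every leading exponent $b$ of $\mathcal N$. By (4.1), $\langle b,a(y)\rangle=0$.

The limit of $n_J$ is $\prod_{k\in J}\exp(Z_kf_{i_k})$. Since $\mathbf b$ is reduced, $N$ of its entries are algebraically independent. By Lemma 2.1 the exponents $b$ span $\mathbb Q^J$, so $a(y)\in\Sigma$. ∎

*Proof of Theorem 3.3.* The algebra $U\otimes\mathbb K[X]$ has a monomial basis, ordered first by the exponent of $X$. Its skew form is $\omega_U\oplus\omega$. The leading exponent of $y\in\mathcal M$ is $(\nu(c(y)),a(y))$.

Let $\Gamma$ be the monoid of these exponents, and let $\Lambda$ be its rational span. Then $\Lambda$ is isotropic. By Corollary 5.2 and Lemma 2.1,
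$$\dim\Lambda\ge\tfrac12(m+N)+r.\tag{6.1}$$
By Lemma 6.1, the second projection $a$ maps $\Lambda$ into $\Sigma$.

Choose a basis $\gamma_1,\dots,\gamma_l$ of $\Lambda$ from $\Gamma$, and put $\gamma=\sum\gamma_j$. By Proposition 4.2, $\Sigma$ is symplectic. Take half of a Darboux basis, spanning a Lagrangian subspace $\Pi\subset\Sigma$ which contains $a(\gamma)$. Put
$$\Lambda_\Pi=\{\eta\in\Lambda:\ a(\eta)\in\Pi\}.$$
The point $\gamma\in\Lambda_\Pi$ is interior to the cone generated by the $\gamma_j$. Hence every point of $\Lambda_\Pi$ near $\gamma$ has a positive multiple in $\Gamma$. So $\Gamma\cap\Lambda_\Pi$ spans $\Lambda_\Pi$.

Suppose $y,y'\in\mathcal M$ have leading exponents in $\Lambda_\Pi$. Their highest components commute. The monomials $X^{a(y)}$ and $X^{a(y')}$ also commute, since $\Pi$ is isotropic. Therefore
$$c(y)c(y')=c(y')c(y).$$
The leading exponents of these commuting elements of $\mathcal O$ span the first projection of $\Lambda_\Pi$. It remains to estimate its dimension.

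The kernel of that projection is $\Pi_0=\{b\in\Pi:(0,b)\in\Lambda\}$. The quotient $\Lambda/\Lambda_\Pi$ embeds in $\Sigma/\Pi\cong\Pi^*$. Since $\Lambda$ is isotropic, its image there annihilates $\Pi_0$. Thus
$$\dim\Lambda/\Lambda_\Pi+\dim\Pi_0\le\dim\Pi=\tfrac12(m-N).$$
By (6.1), the projection has dimension at least
$$\tfrac12(m+N)+r-\tfrac12(m-N)=N+r.$$
So $N+r$ of the commuting elements $c(y)$ have independent leading exponents, and they are algebraically independent.

Conversely, suppose a commutative subalgebra of $U$ has $s$ algebraically independent elements. By Lemma 2.1, its leading exponents span an isotropic space of dimension at least $s$. Proposition 4.3 gives $s\le N+r$. ∎

**(6.2) Example.** For $\mathfrak{sl}_2$ the word is $(0,1,0)$, with $J=\{2\}$ and $\Sigma=\{a_2=2a_3\}$. In the limit, the three coefficients of $\tau(z)$ have highest components
$$x_{11}+x_{22},\qquad-x_{12}X_2^2X_3,\qquad-x_{11}X_1X_2^2X_3.$$
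The last two exponents span $\Sigma$. Taking $\Pi$ to be the line through their sum gives the commuting pair $x_{11}+x_{22}$ and $x_{11}x_{12}$.

## 7. Special values of $q$

*Proof of Theorem 3.4.* Let $v_0=1$, or let $v_0^d$ be the given value of $q$. Let $U_0$ be the span of the PBW monomials over the local ring of $\mathbb C[v^{\pm1}]$ at $v_0$. Its reduction $\bar U$ at $v_0$ is $\mathbb C[G^*]$ or $U_q(\mathfrak g)$, respectively. In both cases the PBW monomials form a monomial basis.

Let $C\subset\mathcal O$ be generated by the $N+r$ elements of Theorem 3.3, and let $C_n$ be the span of their monomials of degree at most $n$. The module $C_n\cap U_0$ is saturated in $U_0$. Its image in $\bar U$ therefore has dimension $\dim C_n\ge cn^{N+r}$, and it involves only indices of norm $O(n)$.

These images lie in the image $\bar C$ of $C\cap U_0$, which is a commutative algebra. By Lemma 2.1, $\bar C$ contains $N+r$ algebraically independent elements. The upper bound in (a) is proved exactly as in section 6.

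Now let $v_0=1$. Commutators vanish on $C\cap U_0$, so $\bar C$ is Poisson commutative.

The entries of $x_V$, for $V$ running over the simple $U$-modules, span $\mathcal O$. In integral bases, their limits are the linearly independent matrix coefficients of $G$. An element of $\mathcal O\cap U_0$ therefore has coefficients regular at $v=1$, and its limit lies in $\mathbb C[G]$. Thus $\bar C\subset\mathbb C[G]$.

The generic leaves of $G^*$ have dimension $2N$, so a family of $N+r$ independent functions in involution is complete. ∎

**(7.1) Remark.** The results extend to semisimple $\mathfrak g$ by taking tensor products. They also hold for the form of $U$ in which $K_\lambda$ is restricted to the root lattice $Q$. Indeed, the coefficients of $\tau_{V_i}(z)$ are homogeneous for the grading of $U$ by $P/Q$, so one may replace them throughout by their $|P/Q|$-th powers.

**(7.2) Remark.** The commuting elements are leading coefficients of polynomials in the transfer matrices, and we have no closed formula for them. We do not assert that they can be chosen to commute with the $K_\lambda$, or to be real for the compact form.
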